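\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hol}{\mathcal{H}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\title[Periodic maximizing measures for $C^1$ diffeomorphisms]{Typical $C^1$ diffeomorphisms and H\"older potentials have a maximizing measure supported on a periodic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-dimensional Riemannian manifold, $\Diff^1(M)$ its space of $C^1$ diffeomorphisms, and $\Hol(M)$ the space of all H\"older functions on $M$ with the inductive limit topology. We prove that, for an open and dense set of pairs $(f,\phi)$ in $\Diff^1(M)\times\Hol(M)$, exactly one $f$ invariant probability measure maximizes the integral of $\phi$, and that it is supported on a hyperbolic periodic orbit. No hyperbolicity is assumed.
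\end{abstract}

\maketitle

\section{Introduction}

Given a continuous map $f$ of a compact space and a continuous potential $\phi$, {\it ergodic optimization} studies the $f$ invariant Borel probability measures for which $\int\phi\,d\mu$ is largest. These are called maximizing measures, and \cite{Je} is a survey of the subject. Its guiding question goes back to the experiments of Hunt and Ott \cite{HO}: is the maximizing measure typically supported on a periodic orbit?

The word typical has been given three meanings. One may fix the dynamics and vary the potential. For expanding maps and Axiom A diffeomorphisms a positive answer was conjectured in \cite{YH} and proved in \cite{Co,HLMXZ}; see \cite{JLS} for Dini potentials. For general shift spaces the answer can be negative, even when periodic measures are dense \cite{HJXZ}. One may instead fix the potential and vary the dynamics in the $C^0$ topology. Periodic maximizing measures then occur for a dense set of homeomorphisms \cite{TA} and, by a theorem of Batista, Gonschorowski and Tal \cite{BGT}, for a dense set of endomorphisms.

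The third possibility, proposed by Yang, Hunt and Ott \cite{YHO}, is to vary both. Hao, Huang, Jenkinson and Li \cite{HHJL1,HHJL2} call this the problem of joint typical periodic optimization. They solved it for several classes, among them beta-transformations, smooth one-dimensional maps and Axiom A diffeomorphisms without cycles. Their results for smooth maps rest on uniform hyperbolicity or on its density, and they leave open the case of general diffeomorphisms, where density fails if $n\ge3$. The results we know for $C^1$ generic non-hyperbolic diffeomorphisms, such as \cite{YZ}, concern generic continuous potentials and do not give typical periodicity.

Here we treat all diffeomorphisms. Let $M$ be a closed connected Riemannian manifold of dimension $n\ge1$. Let $\Hol(M)=\bigcup_{0<\alpha<1}C^\alpha(M)$ carry the finest locally convex topology for which all the inclusions are continuous.

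\begin{thm}\label{main}
There is an open and dense subset of $\Diff^1(M)\times\Hol(M)$ in which every pair has a unique maximizing measure, supported on a hyperbolic periodic orbit.
\end{thm}

This follows from a more precise statement. A Dini modulus is an increasing function $\omega:(0,\infty)\to(0,\infty)$ with $\int_0^1\omega(r)r^{-1}dr<\infty$. We write $\|\zeta\|_\omega=\|\zeta\|_\infty+\sup_{x\ne y}|\zeta(x)-\zeta(y)|/\omega(d(x,y))$, and $\|\zeta\|_\alpha$ if $\omega(r)=r^\alpha$. A pair $(g,\psi)$ is {\it locked} if $g$ has a hyperbolic periodic orbit $O$ and a $C^1$ neighborhood $\mathcal V$ with the following property. For each Dini modulus $\omega$ there is $\varepsilon_\omega>0$ such that, if $g'\in\mathcal V$ and $\|\zeta\|_\omega<\varepsilon_\omega$, the only maximizing measure of $(g',\psi+\zeta)$ is the one on the continuation of $O$.

\begin{thm}\label{precise}
For every nonempty open set $\U\subset\Diff^1(M)$ there is $\alpha_0>0$ with the following property. Given a Lipschitz function $\phi$ and $\varepsilon>0$, there are $g\in\U$ and a Lipschitz function $\psi$ such that $\|\psi-\phi\|_{\alpha_0}<\varepsilon$ and $(g,\psi)$ is locked.
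\end{thm}

The exponent $\alpha_0$ depends on $\U$. So we do not obtain density in $\Diff^1(M)\times C^\alpha(M)$ for a fixed $\alpha$, and that question remains open. We do obtain it in a fixed Banach space for each Dini modulus weaker than H\"older, such as $|\log r|^{-p}$ near $r=0$, with $p>1$.

\begin{cor}\label{banach}
Let $\omega$ be a Dini modulus with $r^\alpha=O(\omega(r))$ as $r\to0$ for every $\alpha>0$, and let $c^\omega(M)$ be the closure of the Lipschitz functions for $\|\cdot\|_\omega$. Then Theorem \ref{main} holds in $\Diff^1(M)\times c^\omega(M)$. In particular its conclusion holds for a $C^1$ generic $f$ and an open and dense set of $\phi\in c^\omega(M)$, and also for a generic $\phi\in c^\omega(M)$ and an open and dense set of $f$.
\end{cor}

The strategy comes from \cite{BGT}. Among the orbit segments that return to the domain of a perturbation, one closes the segment with the best average. The new orbits are concatenations of segments that took part in the comparison, so none of them does better. The difficulty is that the best segment may end on the boundary of the domain, and the remedy found in \cite{BGT} is not $C^1$ small. We use the idea first in an approximate form, many times, at successive levels of a tall tower. Each use halves the amount that later perturbations can add to the maximal average, while the scale shrinks only by a constant factor. The possible gain thus becomes a power of the scale. A H\"older small change of the potential then keeps the best return away from the boundary, and the idea applies in its exact form.

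The paper is organized in two further sections. Section 2 contains a closing lemma that does not lower averages, and the construction of the tower. In Section 3 we perturb the map, distinguish two cases according to how often a maximizing measure visits the tower, and prove the theorems.

\section{Preliminaries}

We assume $\diam M\le1$, and fix $\U$ and a smooth $f_0\in\U$. A smooth diffeomorphism $h$ is $\theta$-small if $Dh(v)$ is within $\theta$ of $v$, for a fixed distance on $TM$, whenever $|v|\le1$. Choose $\theta>0$, $\Lambda\ge2$ and a neighborhood $\U_0$ of $f_0$ such that, for $f\in\U_0$ and $\theta$-small $h$, the map $h\circ f$ is in $\U$ and is $\Lambda$-Lipschitz together with its inverse. From now on {\it small} means $\theta$-small. A composition of small maps with disjoint supports is small. There is $\eta\in(0,1)$ such that, if $R$ is small enough and $d(x,y)\le\eta R$, some $\theta/2$-small map supported in $B(x,R)$ sends $y$ to $x$.

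A {\it constant} may depend on these choices, but not on the potential or on the large integer $W$ introduced below. The letters $C$ and $c$ denote positive constants that can change from line to line. Local computations are made in normal coordinates.

The {\it jump} at $k$ of a sequence $(x_k)$, relative to a map $g$, is $J_k=d(g(x_{k-1}),x_k)$. If it is not zero we say that it {\it lands} at $x_k$. The sequence is an $s$-pseudo-orbit if all $J_k\le s$. It is a {\it cycle} of $g$, whatever its jumps, if it is indexed by a finite cyclically ordered set. A {\it first return} to a set $B$ is a string $x,\dots,g^{\ell-1}(x)$ with $x,g^\ell(x)\in B$ and $g^k(x)\notin B$ for $0<k<\ell$. The sum of $\phi$ along it is $S_\ell\phi(x)$.

We begin with a combinatorial remark.

\begin{lemma}\label{short}
Suppose that $\Z/\ell\Z$ is partitioned into classes and carries real weights. There is a nonempty subset with a cyclic order such that it meets each class at most once, its mean weight is at least that of $\Z/\ell\Z$, and the successor of each of its elements $k$ is in the class of $k+1$.
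\end{lemma}

\begin{proof}
The whole set has the last two properties. If a set with these properties contains two elements of one class, cut it just before each of them and close each arc on itself. Both new sets have the last property, and one has mean weight at least as large as before. Repeat.
\end{proof}

The next lemma is a version of Pugh's linear lemma \cite{Pu,PR}.

\begin{lemma}\label{linear}
Given $\eta'>0$ there are $N$ and $C$ with the following property. Let $F_1,\dots,F_N$ be automorphisms of $\R^n$ with $\|F_t^{\pm1}\|\le\Lambda$, and put $|v|_t=|F_t\cdots F_1v|$ for $0\le t\le N$. Then there are a norm $\|\cdot\|$ with $|v|/C\le\|v\|\le C|v|$ and linear maps $\Pi_0,\dots,\Pi_N$ such that
$$\sum_t\Pi_t=I,\qquad\sum_t\|\Pi_t\|\le8^n,\qquad|\Pi_tv|_t\le\eta'r_t\|v\|,\quad\text{where }r_t=\min_{\|u\|=1}|u|_t.$$
\end{lemma}

\begin{proof}
We first consider an arbitrary infinite sequence of Euclidean norms $|\cdot|_t$, allow $N$ and $C$ to depend on it, and use induction on $n$. If $n=1$ take $\Pi_t=I/(N+1)$.

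If $n>1$, let $u_t$ minimize $|\cdot|_t$ on the standard unit sphere and let $e$ be an accumulation point of $(u_t)$. Let $\pi$ be the projection to $\R^n/\R e$. Apply the induction hypothesis to the quotient norms, with $\eta'/2$, to get $N'$, $\|\cdot\|'$, $\Pi'_t$ and $r'_t$. Let $\varsigma_t$ be the linear section of $\pi$ that is isometric for $|\cdot|_t$. Put $\|v\|=\max\{\|\pi v\|',\epsilon|\langle v,e\rangle|\}$, with $\epsilon>0$ so small that $\|\varsigma_tw\|=\|w\|'$ and $r_t\ge r_t'$ for $t\le N'$. For these $t$ the maps $R_t=\varsigma_t\Pi'_t\pi$ satisfy $\|R_t\|\le\|\Pi'_t\|'$ and
\begin{equation}\label{Rt}
|R_tv|_t\le\tfrac12\eta'r_t\|v\|.
\end{equation}
The map $I-\sum_{t\le N'}R_t$ has the form $v\mapsto l(v)e$ and has norm at most $1+8^{n-1}$.

Take $b$ with $|l(v)|\le b\|v\|$ and $\|v\|\le b|v|$, so that $r_t\ge|u_t|_t/b$ for all $t$. Choose $m\ge2b^2/\eta'$ indices $t>N'$ with $u_t$ close to $e$. Put $R_tv=l(v)u_t/m$ for them, and $R_t=0$ for the other $t>N'$. Then \eqref{Rt} holds for all $t$. If the chosen $u_t$ are close enough to $e$, then $\sum\|R_t\|\le4\cdot8^{n-1}$ and $R=\sum R_t$ satisfies $\|R-I\|\le1/2$. The maps $\Pi_t=R_tR^{-1}$ complete the induction.

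Finally, the space of infinite sequences $(F_t)$ is compact in the product topology. A solution for one sequence and $\eta'/2$ serves all nearby sequences for $\eta'$. A finite subcover gives uniform $N$ and $C$.
\end{proof}

The following closing lemma uses the perturbation boxes and shortcuts of Hayashi \cite{Ha} and Bonatti and Crovisier \cite{BC}. We choose the shortcuts so that averages do not decrease.

Let $f\in\U_0$ have second derivatives bounded by $1/r$, with $r\le1$. Given $N$ and $c_1$, a {\it box} is a finite disjoint union $G$ of open sets $G^i$ of diameter at most $c_1r$, such that $G,f(G),\dots,f^N(G)$ are disjoint. Let $\widehat G$ be the union of these iterates, and $D_G(x)=d(x,M\setminus\widehat G)$. The ball $B(x,D_G(x))$ is connected, so it lies in a single set $f^t(G^i)$.

\begin{lemma}\label{closing}
There are constants $N$, $c_1$ and $C_1\ge1$ with the following property. Let $G$ be a box, let $g=h_0\circ f$ where $h_0$ is a diffeomorphism equal to the identity on $\widehat G$, and let $0<\rho\le1/(2C_1)$. Let $(x_k)$ be a cycle of $g$, with real weights on its indices, whose jumps land in $G$ and satisfy $J_k\le\rho D_G(x_k)$. Then there are a small $h$ supported in $\widehat G$, a nonempty set $I$ of indices, and points $x'_k$ for $k\in I$, such that:
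\begin{itemize}
\item[a)] in some cyclic order, the $x'_k$ form a cycle of $h\circ g$ without jumps;
\item[b)] the mean weight of $I$ is at least that of the whole cycle;
\item[c)] $d(h(y),y)\le C_1\rho D_G(y)$ for all $y$, and $d(x'_k,x_k)\le C_1\rho D_G(x_k)$;
\item[d)] $d(x'_k,x'_l)\ge\rho D_G(x_k)/C_1$ for distinct $k,l\in I$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K$ be the number, depending only on $n$, that is found below. Put $\Omega=9/\eta$, choose $\eta'$ with $8\eta'\Omega^{K+1}<1$, and take $N$ from Lemma \ref{linear}. In each $G^i$ take coordinates centered at one of its points, and apply that lemma to the derivatives of $f$ along the orbit of this point. If $c_1$ is small then, for $0\le t\le N$, the map $f^t$ is $2$-bi-Lipschitz on $G^i$ from $|\cdot|_t$ to $d$.

For $x\in G^i$ let $s(x)$ be the power of $2$ in $[C_0\rho D_G(x),2C_0\rho D_G(x))$. The constant $C_0$ is chosen so that a jump of the cycle landing at $x$ has $\|\cdot\|$-length at most $s(x)$. If $C_1$ is large, the $\|\cdot\|$-ball of radius $5\cdot8^ns(x)$ about $x$ lies in $B(x,D_G(x)/2)$, and so $s/s(x)\in[1/4,4]$ on it. For each power $s$ of $2$, partition $\R^n$ into the Voronoi cells of a maximal $s/2$-separated set for $\|\cdot\|$. Call two points of $G^i$ equivalent if they have the same $s$ and lie in the same cell for that $s$.

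The visits of the cycle to $\widehat G$ consist of {\it passages} $x,f(x),\dots,f^N(x)$ with $x\in G$. Apply Lemma \ref{short}, putting indices in the same class when their points lie in $G$ and are equivalent. The other classes are singletons. In the new cycle, different passages start at inequivalent points. If a passage starts at $x$ and $y$ is the image under $g$ of the preceding point, then $\|x-y\|\le2s(x)$.

Replace the point $f^t(x)$ of this passage by $f^t(a_t)$, where
$$a_t=y+(\Pi_0+\dots+\Pi_t)(x-y).$$
Then $a_N=x$ and $\|a_t-x\|\le2\cdot8^ns(x)$. Do this for all passages, and call the resulting cycle $(p_k)$. If $p_k=f^t(a_t)$, put $R_k=r_ts(x)/2$. The jump at $k$ is at most $2|\Pi_t(x-y)|_t\le8\eta'R_k$. For large $C_1$ we also have $R_k\le D_G(p_k)/2$.

Any point of the cycle in $B(p_k,R_k)$ is therefore a point $f^t(a'_t)$ of a passage starting at some $x'\in G^i$, and $\|a'_t-a_t\|\le s(x)$. Hence $\|x-x'\|\le5\cdot8^n\max\{s(x),s(x')\}$, and $s(x')/s(x)\in[1/4,4]$. By a volume count, such points $x'$ fall into at most $K=K(n)$ equivalence classes. So $B(p_k,R_k)$ contains $p_l$ for at most $K$ indices $l$.

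Consequently there is $b_k=8\eta'R_k\Omega^j$, with $0\le j\le K$, such that no $d(p_k,p_l)$ lies in $(b_k,\Omega b_k]$. The {\it cluster} of $k$ is $\{l:d(p_k,p_l)\le b_k\}$. Go through the indices with $p_k\in\widehat G$ in order of decreasing $b_k$, and select the cluster of $k$ unless $k$ is in a cluster already selected. Because of the empty annuli, the selected clusters are disjoint. Thus $b_l\le b_k$ for every $l$ in the selected cluster of $k$, and the jump at $l$ is at most $b_k$.

Apply Lemma \ref{short} again, with the selected clusters and singletons as classes. This gives $I$, and we put $x'_l=p_l$. If $l\in I$ is in the selected cluster of $k$, its new jump is at most $3b_k$, and all other remaining points are at distance at least $(\Omega-1)b_k$ from $x'_l$. The balls $B(x'_l,\Omega b_k/3)$ are therefore disjoint. Since $3b_k=\eta\Omega b_k/3$, a small map $h$ supported in these balls removes all the jumps. Finally, $s(x)$, $R_k$ and $b_k$ are comparable, up to constants, to $\rho D_G$ on $B(p_k,R_k)$. This gives c) and d).
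\end{proof}

We shall need a tower of height proportional to $W$ whose pieces are only exponentially small in $W$. From now on $W$ is a large power of $2$. A positive number depending on $W$ is {\it moderate} if it is at least $e^{-CW}$ for a constant $C$.

Periodic orbits of period at most $W$ are an obstacle to such a tower, so we first make them hyperbolic with moderate bounds. Quantitative Kupka--Smale theorems go back to Yomdin \cite{Yo} and Kaloshin and Hunt \cite{KH}. We need only one value of $W$ at a time, and only $C^1$ smallness.

Let $p_0$ be a large constant and put
$$\Theta_p=\Lambda^{\max\{p,p_0\}},\qquad A=8n+5,\qquad\kappa_p=\Theta_p^{-A},\qquad A'=n(A+3)+1.$$
Let $P_p(f)$ be the set of periodic points of period at most $p$. A smooth $f$ is {\it $(p,r)$-tame} if its second derivatives are bounded by $1/r$, the multipliers of the points of $P_p(f)$ have moduli outside $[1-\kappa_p,1+\kappa_p]$, and
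\begin{equation}\label{tame}
d(x,P_p(f))\le\Theta_p^{A'}d(x,f^q(x))\qquad\text{if }1\le q\le p\text{ and }d(x,f^q(x))\le r.
\end{equation}
The distance to the empty set is $\infty$.

\begin{lemma}\label{KS}
There is a $(W,r)$-tame $f\in\U_0$ with $r\le1$ moderate. The distances between distinct points of $P_W(f)$ have a moderate lower bound.
\end{lemma}

\begin{proof}
The map $f_0$ is vacuously $(1/2,r_0)$-tame for a constant $r_0$. We show that a $(p/2,r)$-tame map $f$ has a perturbation of $C^1$ size $C/\Theta_p$ which is $(p,r\Theta_p^{-C})$-tame, where $C$ does not depend on $p_0$. Doing this for $p=1,2,4,\dots,W$ proves the first assertion, since $\sum1/\Theta_p$ is as small as we wish for large $p_0$, and $\prod\Theta_p\le e^{CW}$.

Write $\Theta=\Theta_p$, $\kappa=\kappa_p$ and $P=P_{p/2}(f)$. We take $p_0$ so large that factors $Cp$ are bounded by $\Theta$. We use two facts on matrices $F,F'$ of norm at most $\Theta^2$.
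\begin{itemize}
\item[(i)] If $|\lambda|\le2$ and $\lambda$ is at distance at least $\kappa/2$ from the spectrum of $F$, then $\|(F-\lambda)^{-1}\|\le\|F-\lambda\|^{n-1}/|\det(F-\lambda)|\le(\Theta^3/\kappa)^n=\Theta^{A'-1}$.
\item[(ii)] Each eigenvalue of $F'$ is within $\Theta^3\|F-F'\|^{1/n}$ of one of $F$ \cite[Chapter VIII]{Bh}.
\end{itemize}

There is $b=r\Theta^{-C}$ with the following property. If $z$ has period $m\le p$ and its multipliers have moduli outside $[1-\kappa,1+\kappa]$, then
\begin{equation}\label{local}
d(x,z)\le\Theta^{A'}d(x,f^q(x))\qquad\text{for }d(x,z)\le b,\ 1\le q\le p.
\end{equation}
If $m$ divides $q$ this follows from (i) and Taylor's formula, as $f^q$ has second derivatives at most $\Theta^3/r$. Otherwise $f^q(z)$ is another fixed point of $f^m$, so it is outside the ball just found, and it suffices to divide the radius by $\Theta^2$. Applied to the final map, \eqref{local} also gives the second assertion of the lemma.

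Put $a=b\Theta^{-A'-5}$ and, for $p/2<q\le p$,
$$X_q=\{x:\ d(x,P)\ge b,\ d(x,f^q(x))\le\Theta a\}.$$
We claim that
\begin{equation}\label{simple}
d(x,f^j(x))>\Theta^2a\qquad\text{for }x\in X_q,\ 0<j<q.
\end{equation}
If not, both $f^j(x)$ and $f^{q-j}(x)$ are within $\Theta^4a$ of $x$. One of $j$ and $q-j$ is at most $p/2$, so \eqref{tame} gives $d(x,P)<b$, a contradiction.

Let $\{z_i\}$ be a maximal $a$-separated subset of $\bigcup X_q$. Fix a smooth function $\chi$ equal to $1$ on $B(0,10)$ and supported in $B(0,20)$. In coordinates at $z_i$ put
$$h_i(y)=y+\chi(y/a)(v_i+t_iy),$$
where the $v_i$ and $t_i$ are independent and uniformly distributed in $\{|v|\le a/\Theta\}$ and $[-1/\Theta,1/\Theta]$. Let $h$ be the composition of the $h_i$ in a fixed order, and $f'=h\circ f$. At most $C$ factors act near any point. So $h$ has $C^1$ size at most $C/\Theta$, the second derivatives of $f'$ are at most $1/a$, and $d(f'^j(x),f^j(x))\le Ca$ for $0\le j\le p$.

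Let $s=(\kappa\Theta^{-10})^n$, and let $\mathcal N_q$ be a maximal $sa$-separated subset of $X_q$. Let $E_i$ be the event that, for some $q$ and some $x\in\mathcal N_q$ with $d(x,z_i)\le a$, both of the following hold: $d(x,f'^q(x))\le\Theta^2sa$, and $Df'^q(x)$, in coordinates at $z_i$, has an eigenvalue with modulus in $[1-2\kappa,1+2\kappa]$.

To estimate its probability, fix $q$, $x$ and all parameters except $(v_i,t_i)$. Let $h_+$ be the composition of the factors that come after $h_i$. By \eqref{simple}, $f'^q=h_+\circ h_i\circ\Phi$ near $x$, where $\Phi$ does not depend on $(v_i,t_i)$. The first condition forces $h_i(\Phi(x))$ to be within $C\Theta^2sa$ of $h_+^{-1}(x)$. Then $h_i$ is affine near $\Phi(x)$, and for each $t_i$ the condition has probability at most $(C\Theta^3s)^n$. Moreover $Df'^q(x)$ is then within $\Theta^3s$ of $(1+t_i)F$, for the fixed matrix $F=Dh_+(h_+^{-1}(x))D\Phi(x)$. By (ii), the second condition confines $t_i$ to a set of probability at most $C\kappa\Theta$. There are at most $Cps^{-n}$ pairs $(q,x)$, so $E_i$ has probability at most $\kappa\Theta^{3n+2}$.

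The event $E_i$ involves only the parameters of those $z_l$ within $\Theta^2a$ of one of $f(z_i),\dots,f^p(z_i)$. There are at most $\Theta^{2n+1}$ such $l$, and each $l$ is involved in at most $\Theta^{3n+1}$ events. The Lov\'asz local lemma \cite[Chapter 5]{AS} says that finitely many events of probability at most $\varrho$, each mutually independent of all but $\Delta$ others, can be avoided simultaneously if $e\varrho(\Delta+1)\le1$. Here $\varrho\Delta\le\kappa\Theta^{8n+4}=1/\Theta$. We fix parameters for which no $E_i$ occurs.

Put $r'=sa\Theta^{-A'-1}$, and suppose that $d(x,f'^q(x))\le r'$ with $1\le q\le p$. Then $d(x,f^q(x))\le\Theta a$. If $q\le p/2$ or $d(x,P)<b$, then \eqref{tame} or \eqref{local} gives $d(x,P)\le b\Theta^{-4}$. The first $p$ iterates of $x$ then avoid the support of $h$, so $f'^q(x)=f^q(x)$, and the required inequality holds. The points of $P$ keep their periods and multipliers.

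Otherwise $x\in X_q$, and there is $x'\in\mathcal N_q$ within $sa$ of $x$. It satisfies the first condition of some $E_i$, so it fails the second. On $B(x',2sa)$ the derivative of $f'^q$ varies by at most $\Theta^4s\le\Theta^{1-A'}/2$, and by (ii) its eigenvalues have moduli outside $[1-\kappa,1+\kappa]$. By (i) and the contraction principle, $f'^q$ has a fixed point within $\Theta^{A'}d(x,f'^q(x))$ of $x$. Its period is $q$, by \eqref{simple}.

Taking $x$ periodic in these two cases gives the condition on multipliers. So $f'$ is $(p,r')$-tame.
\end{proof}

We fix this $f$ and $r$, and write $P=P_W(f)$, $\Theta=\Lambda^W$ and $\kappa=\Theta^{-A}$.

\begin{lemma}\label{block}
There are a moderate $\delta_0<1$ and disjoint open neighborhoods $U_z$ of the points $z\in P$, with union $U$, such that:
\begin{itemize}
\item[a)] $\diam U_z\le e^{-W}$, and $z$ is the point of $P$ nearest to each point of $U_z$. If $x\in U_z$, $x'\in U$ and $d(f(x),x')\le\delta_0$, then $x'\in U_{f(z)}$.
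\item[b)] If $f^k(x)\in U$ for $|k|\le2W$, then $B(x,\delta_0)\subset U$.
\item[c)] If $s\le\delta_0^2$, every finite $s$-pseudo-orbit of $f$ in $U$ stays within $s/\delta_0$ of an orbit of $f$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a point $z$ in each orbit of $P$. Let $m$ be its period and $F=Df^m(z)$, and split vectors into stable and unstable parts $v^s,v^u$. Integrating the resolvent over the circles $|\lambda|=1\pm\kappa/2$ and using (i), we see that
$$|v|_*=\max\Big\{\sup_{j\ge0}(1-\kappa/2)^{-j}|F^jv^s|,\ \sup_{j\ge0}(1+\kappa/2)^j|F^{-j}v^u|\Big\}$$
satisfies $|v|/2\le|v|_*\le\Theta^C|v|$. For a sufficiently small moderate $b$, the map $f^m-F$ is $\kappa/10$-Lipschitz for this norm on $\{|v|_*<2b\}$. Put $U_{f^k(z)}=f^k(\{|v|_*<b\})$ for $0\le k<m$. Since the points of $P$ are at moderate distances, a) holds if $b$ and $\delta_0$ are small enough.

In b), write $x=f^k(v)$ with $v\in U_z$ and $0\le k<m$. By a), $f^{\pm m}(v)\in U_z$. The forward condition gives $|v^u|_*\le b(1+\kappa/10)/(1+\kappa/2)$, and the backward one gives $|v^s|_*\le(1-\kappa/2+\kappa/10)b$. So $|v|_*\le(1-\kappa/4)b$, and b) follows.

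In c), the pseudo-orbit follows one orbit of $P$, and its points in $U_z$ form a pseudo-orbit of $f^m$ with $|\cdot|_*$-errors at most $s'=\Theta^Cs$. Consider the usual shadowing operator, which pushes stable coordinates forward, pulls unstable coordinates back, and keeps the first stable and the last unstable coordinate. It is a contraction of ratio $1-\kappa/4$ on the sequences within $4s'/\kappa$ of this pseudo-orbit. Its fixed point is an orbit of $f^m$, and the remaining times cost a factor $\Theta$.
\end{proof}

We now build the tower, a quantitative relative of the topological towers of \cite{BC}. The proof uses one round of color reduction in the manner of Linial \cite{Li}; see \cite{Be} for the use of such algorithms in dynamics.

\begin{proposition}\label{tower}
There are an integer $H$ with $cW\le H\le W$, a moderate $\delta\le\min\{\delta_0,e^{-W}\}$ and finitely many open sets $V^i$ with the following properties. Here $V_t=\bigcup_if^t(V^i)$, the tower is $V_0\cup\dots\cup V_H$, and $D$ is the distance to its complement.
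\begin{itemize}
\item[a)] The pieces $f^t(V^i)$, $0\le t\le H$, have diameter at most $e^{-W}r$. They are at distance at least $\delta$ from each other and from $P$.
\item[b)] Let $(x_k)_{k\in\Z}$ be a $2\delta$-pseudo-orbit of $f$. If $x_k\notin U$ and $0\le t\le H$, there is $l$ with $|l-k|\le W^8$, $x_l\in V_t$ and $D(x_l)\ge2\delta$.
\item[c)] Let $g=h\circ f$, where $h$ is small, is supported in the tower and moves points by at most $\delta$. Let $s\le\delta^2$ and $0\le t\le H$. Suppose that a cycle of $g$ is not contained in $U$, that $d(x_0,P)\le\delta$ and $J_0\le s$, and that it has no other jump. Then its points can be moved by at most $s/\delta$ to give a cycle whose jumps are at most $s/\delta$ and land in $V_t\cap\{D\ge\delta\}$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Balls in general position.} By Lemma \ref{block} b), $d(P,M\setminus U)\ge\delta_0$. By \eqref{tame} there is then a moderate $a\le\min\{r,\delta_0/10\}$ such that
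\begin{equation}\label{noreturn}
d(x,f^q(x))>10a\qquad\text{if }d(x,M\setminus U)\le4a,\ 1\le q\le W.
\end{equation}
Let $z_1,\dots,z_m$ be a maximal $a$-separated subset of $M\setminus U$, so that $m\le e^{CW}$. For radii $a_i\in[2a,3a]$ put $B_i=B(z_i,a_i)$ and $Y=\bigcup B_i$. The set $Y$ contains all points within $a$ of $M\setminus U$. Define
$$I(x,w,\epsilon)=\{i:\ |d(f^k(x),z_i)-a_i|\le\epsilon\text{ for some }|k|\le w\}.$$

If the radii are independent and uniform, the probability that $\#I(x,W,2\epsilon)>n$ for a given $x$ is at most $(CmW\epsilon/a)^{n+1}$. An $\epsilon/\Theta$-dense subset of $M$ needs only $C(\Theta/\epsilon)^n$ points. So there are a moderate $\epsilon\le a$ and radii such that $\#I(x,W,\epsilon)\le n$ for all $x\in M$.

Put $L=\lfloor W/(2n+6)\rfloor$. For $0\le j\le n+1$ put $\epsilon_j=2^{j-n-1}\epsilon$ and $I_j(x)=I(x,(j+2)L,\epsilon_j)$. These sets increase with $j$, so there is a least $j(x)\le n$ with $I_{j(x)}(x)=I_{j(x)+1}(x)$. Let $\delta_1=\epsilon_0\Theta^{-12}$. Every $\delta_1$-pseudo-orbit of $f$ satisfies
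\begin{equation}\label{track}
d(x_{k+l},f^l(x_k))\le\epsilon_0/4\qquad\text{for }|l|\le10W.
\end{equation}

{\it Marked times.} Let $(x_k)_{k\in\Z}$ be such a pseudo-orbit. Call $k$ active if $x_k\in Y$, and then let $\iota_k$ be the least $i$ with $x_k\in B_i$. Two distinct active times are neighbors if they differ by at most $L$. By \eqref{noreturn} and \eqref{track}, neighbors have different values of $\iota$.

Let $p$ be the least prime that divides none of the numbers $\iota_k-\iota_l$, for $l$ a neighbor of $k$. Give $k$ the color $(p,\iota_k\bmod p)$. The product of these numbers has at most $CW^2$ prime factors, so $p\le W^3$. Thus there are at most $W^6$ colors, which we order lexicographically, and neighbors have different colors.

We mark an active time $k$ with type 1 if its color is smaller than those of all its neighbors, with type 2 if it has no earlier neighbor, and with type 3 if it has no later neighbor. Two marks of the same type are more than $L$ apart. Every active time is within $LW^6$ of a mark of type 1. The marks at $k$ depend only on which balls $B_i$ contain $x_l$ for $|l-k|\le2L$.

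{\it Classes.} Consider a mark at time $0$, and put $x=x_0$ and $j=j(x)$. For each $i\in I_j(x)$, \eqref{noreturn} shows that there is exactly one $k_i$ with $|k_i|\le W/2$ and $d(f^{k_i}(x),z_i)\le4a$. Record whether $x_{k_i}\in B_i$, in increasing order of $i$. The {\it class} of the mark consists of its type, the number $j$ and this binary word. Marks at other times are classified by shifting the sequence. Number the classes $1,\dots,K_1$, where $K_1$ depends only on $n$. Let $Z_\gamma\subset Y$ be the set of points that carry a mark of class $\gamma$ in some $\delta_1$-pseudo-orbit. We claim that
\begin{equation}\label{sep}
d(f^l(x),x')>\delta_1\qquad\text{for }x,x'\in Z_\gamma,\ 1\le l\le L.
\end{equation}

Suppose not, and index the two pseudo-orbits so that $x=x_0$ and $x'=x'_l$. For $|k|\le W$ the points $x_k$, $x'_k$ and $f^{k-l}(x')$ are within $\epsilon_0/2$ of $f^k(x)$. Hence $I_j(x)\subset I_{j+1}(x')=I_j(x')$, and by symmetry $I_j(x)=I_j(x')$.

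For $|k|\le2L$ the points $x_k$ and $x'_k$ now lie in the same balls $B_i$. If $i\notin I_j(x)$, this holds because $|d(f^k(x),z_i)-a_i|>\epsilon_0$. If $i\in I_j(x)$, it holds at $k=k_i$ because the words agree, and at other times neither point is in $B_i$. So $(x'_k)$ has marks of the same type at $0$ and at $l$. This contradiction proves \eqref{sep}.

{\it The tower.} Put $s_\gamma=\delta_1\Theta^{-2\gamma}$. Take the balls of radius $3s_\gamma$ about the points of a maximal $s_\gamma$-separated subset of $Z_\gamma$, and list them all in order of increasing $\gamma$. An {\it encounter} of a listed ball $B$ is a pair $(B',k)$, where $B'$ is $B$ or an earlier ball, $|k|\le L/2$, and $f^k(B)$ meets $B'$.

All encounters of $B$ with balls of one class $\gamma'$ have the same $k$. Indeed, two values $k<k'$ would give centers $z',z''\in Z_{\gamma'}$ with $d(f^{k'-k}(z'),z'')\le12\Lambda^Ls_{\gamma'}\le\delta_1$, contrary to \eqref{sep}. For the class of $B$ itself this value is $0$. In either case $\diam f^k(B)\le6s_{\gamma'}$, so $B$ has at most $K_2=K_2(n)$ encounters in all.

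Let $H=\lfloor L/(20K_2)\rfloor$. Going down the list, choose integers $o(B)\in[0,L/4]$ such that $|o(B)-o(B')-k|>H$ for each encounter with $B'\ne B$. This excludes fewer than $L/4$ values, so it is possible. The sets $f^{o(B)+t}(B)$, for $0\le t\le H$, are then pairwise disjoint. Let the $V^i$ be the sets $f^{o(B)}(B(z,2s_\gamma))$, where $B=B(z,3s_\gamma)$, and put $\delta=s_{K_1}\Theta^{-3}$.

Each point of the tower is within $L/2$ iterates of a point at distance less than $4a<\delta_0$ from $M\setminus U$. By Lemma \ref{block} b),
\begin{equation}\label{outside}
\text{if $f^k(x)\in U$ for all $|k|\le3W$, then $x$ is not in the tower.}
\end{equation}
Now a) is clear. If a $2\delta$-pseudo-orbit has a mark of class $\gamma$ at $k$, then $x_k$ is within $s_\gamma$ of the center of a listed ball $B$ of that class. Therefore
\begin{equation}\label{hit}
x_l\in V_t\ \text{ and }\ D(x_l)\ge2\delta\qquad\text{for }l=k+o(B)+t\in[k,k+W].
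\end{equation}
This gives b).

For c), extend the cycle periodically to a $2\delta$-pseudo-orbit of $f$. Since it leaves $U$, it has active times. Let $k_-<0<k_+$ be those nearest to $0$. By \eqref{track}, $|k_\pm|>10W$, so both are marked. Put $\mathcal I=[k_-+4W,k_+-4W]$. By \eqref{track} and \eqref{outside}, for $k\in\mathcal I$ no point within $\delta_1$ of $x_k$ is in the tower. Hence $(x_k)_{k\in\mathcal I}$ is an $s$-pseudo-orbit of $f$ in $U$. It stays within $s/\delta_0\le\delta_1$ of an orbit segment $(y_k)$ of $f$, which is also an orbit segment of $g$.

Let $l_-<0<l_+$ be the times nearest to $0$ at which $x_l\in V_t$ and $D(x_l)\ge2\delta$. They are outside $\mathcal I$, and by \eqref{hit} they are within $5W$ of it. Also $l_+-l_-$ is at most the length of the cycle. Extend $(y_k)$ to $[l_-,l_+]$ by iterating $g$, so that $d(y_k,x_k)\le\Theta^5s/\delta_0\le s/(2\delta)$. Replace $x_k$ by $y_k$ for $l_-\le k<l_+$. The only jumps are now at $l_-$ and $l_+$, and they are as required.
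\end{proof}

\section{Construction of the perturbed diffeomorphism}

In proving Theorem \ref{precise} we may assume that $|\phi|\le1$ and $\Lip\phi\le1$. A function depending on $W$ is {\it negligible} if it is bounded by $e^{-cW}$ in absolute value and its Lipschitz constant is at most $e^{CW}$.

By Proposition \ref{tower} a), we can interpolate, within distance $\delta/2$ of each piece of the tower, between $\phi$ and one of its values on the piece. This gives a function $\phi_1$ which is constant on every piece and satisfies
$$|\phi_1|\le1,\qquad|\phi_1-\phi|\le2e^{-W},\qquad\Lip\phi_1\le e^{CW}.$$
We write $\beta(g)$ for the maximum of $\int\phi_1d\mu$ over the $g$ invariant probability measures.

Let $\mathcal G_t$ be the set of maps $h\circ f$, where $h$ is small, is supported in $V_0\cup\dots\cup V_{t-1}$ and moves points by at most $\delta$. Let $E(g,t,\rho)$ be the supremum of $\beta(g)$ and of the averages of $\phi_1$ over all cycles of $g$ whose jumps land in $V_t$ and satisfy $J_k\le\rho D(x_k)$. The next lemma says that this number also bounds what can be gained by perturbing at the following levels.

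\begin{lemma}\label{compare}
For each $m\ge1$ there is $C(m)$, independent of $W$, with the following property. Let $t+m\le H$, $g\in\mathcal G_t$ and $0<\rho\le1/C(m)$. Let $h$ be a diffeomorphism supported in $V_t\cup\dots\cup V_{t+m-1}$ with $d(h(y),y)\le\rho D(y)$. Then
$$E(h\circ g,t+m,\rho)\le E(g,t,C(m)\rho).$$
\end{lemma}

\begin{proof}
Put $X=V_t\cup\dots\cup V_{t+m}$, and consider a cycle of $h\circ g$ whose jumps land in $X$ and are at most $\rho D$. As a cycle of $g$, its jumps land in $X$ and are at most $3\rho D$. Such a jump stays inside one piece. So the visits to $X$ consist of strings $x_k,\dots,x_{k+m}$ with $x_{k+j}\in f^{t+j}(V^i)$, along which $D$ changes by bounded factors.

Replace each string by $f^{-m}(x_{k+m}),\dots,x_{k+m}$. The values of $\phi_1$ do not change. The remaining jumps land in $V_t$ and are at most $C(m)\rho D$. Thus the average of the cycle is at most $E(g,t,C(m)\rho)$.

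It remains to bound $\int\phi_1d\mu$ for an ergodic measure $\mu$ of $h\circ g$. If $\mu(X)=0$, then $\mu$ is $g$ invariant. Otherwise take a generic recurrent point in $X$. Its close returns give cycles of the above kind, whose averages tend to $\int\phi_1d\mu$.
\end{proof}

\begin{proposition}\label{halving}
There are $t_*\le H/2$, $g_*\in\mathcal G_{t_*}$, a moderate $\rho_*\le1$ and $\xi\in[e^{-W},e^{-cW}]$ such that
$$u:=E(g_*,t_*,\rho_*)\le\beta(g_*)+\xi^4.$$
\end{proposition}

\begin{proof}
Let $C_2=\max\{2C_1,C(N+1)\}$, $t_j=j(N+1)$ and $\rho_j=\delta C_2^{-3j}$. Starting from $g_0=f$, we construct $g_j\in\mathcal G_{t_j}$ such that the numbers $e_j=E(g_j,t_j,\rho_j)-\beta(g_j)$ satisfy $e_{j+1}\le e_j/2$.

If $E(g_j,t_j,\rho_j/C_2^2)\le\beta(g_j)+e_j/2$, take $g_{j+1}=g_j$ and apply Lemma \ref{compare} with $h$ the identity.

Otherwise one of the cycles in the definition of this number has average greater than $\beta(g_j)+e_j/2$. Close it by Lemma \ref{closing}, with the box $V_{t_j}$ and the weights $\phi_1(x_k)$, and put $g_{j+1}=h\circ g_j$. Points are moved only inside their pieces, so $\beta(g_{j+1})\ge\beta(g_j)+e_j/2$. Since $d(h(y),y)\le\rho_jD(y)/C_2\le\delta$, we have $g_{j+1}\in\mathcal G_{t_{j+1}}$, and Lemma \ref{compare} gives $E(g_{j+1},t_{j+1},\rho_{j+1})\le E(g_j,t_j,\rho_j)$.

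Stop at $j=\lfloor H/(2N+2)\rfloor$ and put $\xi=2^{-j/5}$. Then $e_j\le2\xi^5\le\xi^4$.
\end{proof}

Proposition \ref{halving} bounds averages, but a very long return could still have a large sum. We need a place where the possible gain is much smaller than the frequency of visits.

Let $\Gamma=V_{t_*}\cap\{D\ge\delta\}$ and $\sigma=e^{-W}\rho_*\delta$, and let $S$ be a maximal $\sigma$-separated subset of $\Gamma$. Assign numbers $\gamma(z)\in\{0,\dots,K_3-1\}$ to its points, with $K_3=K_3(n)$, so that balls $B(z,2\sigma)$ with the same number are disjoint. Choose a constant $j_0$ with $\xi^{j_0}\#S\le\xi/2$. For $z\in S$ and $0\le j<j_0$, the {\it column} $(z,j)$ is
$$\bigcup_{t=0}^{2N+1}f^{\tau+t}(B(z,2\sigma)),\qquad\text{where }\tau=\tau(z,j)=1+(2N+2)(jK_3+\gamma(z)).$$
The columns are disjoint. They lie strictly between the levels $t_*$ and $t_*+m_0$, where $m_0=1+(2N+2)j_0K_3$ is a constant.

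A small map is {\it permitted} in a column if it is supported there and moves points by at most $\sigma\Lambda^{-2m_0}/2$. Let $g=h\circ g_*$, where $h$ is a composition of permitted maps in distinct columns. On the columns $D\ge\delta\Lambda^{-m_0}/2$, so for large $W$ Lemma \ref{compare} applies with $\rho=\rho':=\rho_*/C(m_0)$. It gives
\begin{equation}\label{calm}
\beta(g)\le E(g,t_*+m_0,\rho')\le u.
\end{equation}
The bound on displacements also gives
\begin{equation}\label{transport}
g^\tau(B(z,\sigma))\subset f^\tau(B(z,3\sigma/2))\qquad\text{for }\tau=\tau(z,j).
\end{equation}

Start with $g=g_*$ and with all columns unused, and repeat the following step. Take an ergodic maximizing measure $\mu$ of $(g,\phi_1)$, and stop if $\mu(\Gamma)<\xi$. Otherwise the balls $B(z,\sigma)$ of measure greater than $\xi^{j_0}$ have measures adding up to at least $\xi/2$. So, for some $j<j_0$, at least $\xi^{1-j}/(2j_0)$ points $z\in S$ satisfy
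$$\xi^{j+1}<\mu(B(z,\sigma))\le\xi^j.$$
Choose one of them for which the column $(z,j)$ is unused. If some $h$ permitted in it satisfies $\beta(h\circ g)>\beta(g)+\xi^{j+2}$, replace $g$ by $h\circ g$ and declare the column used. If not, stop.

By \eqref{calm}, the total increase of $\beta$ is at most $\xi^4$. Hence at most $\xi^{2-j}$ columns with a given $j$ are ever used. This is less than $\xi^{1-j}/(2j_0)$, so the choice is always possible. The process ends, with a map $g$ and a measure $\mu$, in one of two ways:
\begin{itemize}
\item[I] There is an unused column $(z,j)$ with $\mu(B(z,\sigma))>\xi^{j+1}$, and every $h$ permitted in it satisfies $\beta(h\circ g)\le\beta(g)+\xi^{j+2}$.
\item[II] $\mu(\Gamma)<\xi$.
\end{itemize}

In each case we shall find $\tilde g\in\U$ and $\psi$, with $\psi-\phi_1$ negligible, that have the following property.
\begin{itemize}
\item[$(*)$] The map $\tilde g$ has a hyperbolic periodic orbit $O$ that carries a maximizing measure of $\psi$, with average $\beta_*$. Some point of $O$ has a neighborhood $B$ such that $S_\ell(\psi-\beta_*)\le0$ along every first return to $B$.
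\end{itemize}

\subsection{Case I}

Write $\beta=\beta(g)$, $\lambda=\xi^{j+2}$ and $\tau=\tau(z,j)$. The sets $G=f^\tau(B(z,2\sigma))$ and $G'=f^{N+1}(G)$ are boxes, and the column is the disjoint union of $\widehat G$ and $\widehat{G'}$. Since $D_G,D_{G'}\le C\sigma$, there is a constant $\rho\le1/(2C_1)$ for which Lemma \ref{closing}, in either box, produces permitted maps. The composition of one such map from each box is also permitted.

We first make a periodic orbit that is almost maximizing. By \eqref{transport}, the set $f^\tau(B(z,3\sigma/2))$ has measure greater than $\lambda/\xi$, and $D_G\ge\sigma/C$ on it. So it contains a Borel set $Q$ with $\diam Q\le\rho\inf_QD_G$ and $\mu(Q)\ge\lambda/(C_3\xi)$, where $C_3$ is a constant. The function
$$w=\phi_1-\beta-2\lambda+3C_3\xi\,\mathbf 1_Q$$
has $\int w\,d\mu\ge\lambda>0$. By the ergodic theorem, some first return $x_0,\dots,x_{\ell-1}$ to $Q$ has a positive sum of $w$.

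Regard this return as a cycle, and apply Lemma \ref{closing} in $G$ with weights $w(x_k)$. We get a permitted $h$ and a periodic orbit $O_1$ of $g'=h\circ g$. The index $0$ is kept, for otherwise the average of $\phi_1$ on $O_1$ would exceed $\beta+2\lambda$. By part d) of the lemma the cycle runs through $O_1$ only once, so
\begin{equation}\label{O1}
\sum_{x\in O_1}(\phi_1(x)-\beta-2\lambda)\ge-3C_3\xi.
\end{equation}

By parts c) and d), the point $x_*=g'^{N+1}(x'_0)$ lies in $G'$, satisfies $D_{G'}(x_*)\ge\sigma/C$, and is at distance at least $\sigma/C$ from the rest of $O_1$. Take $R=\sigma/C$ so small that $B(x_*,2R)$ contains no other point of $O_1$, and that $2R\le\rho D_{G'}$ on the closed ball $B$ of radius $R$ about $x_*$. Every first return of $g'$ to $B$ is then a cycle that Lemma \ref{closing} can close in $G'$. By the hypothesis of Case I, its average of $\phi_1$ is at most $\beta+\lambda$.

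Let $\chi$ be the piecewise linear function of $d(\cdot,x_*)$ that equals $1$ at $0$, equals $-1$ on $[\eta R/4,R]$, and equals $0$ on $[2R,\infty)$. Put
$$\psi=\phi_1+2C_3\xi\,(\chi+\chi\circ g').$$
Then $\psi-\phi_1$ is negligible. Since $\chi\le0$ outside $B$, a first return of $g'$ to $B$ from $x$ to $y=g'^\ell(x)$ satisfies
\begin{equation}\label{barrier}
S_\ell\psi(x)\le\ell(\beta+\lambda)+2C_3\xi\,(\chi(x)+\chi(y)).
\end{equation}

We now close the best return, as in \cite[Case II(a)]{BGT}. Let $\beta_*$ be the supremum of the averages of $\psi$ over the first returns of $g'$ to $B$. The orbit $O_1$ is one of them, so $\beta_*>\beta+2\lambda$ by \eqref{O1}. By \eqref{barrier}, the first returns with average above $\beta+2\lambda$ have bounded length. As $B$ is closed, a maximizing sequence accumulates on an orbit segment from $B$ to $B$ with average $\beta_*$. This segment is a concatenation of first returns, so one of them has average $\beta_*$.

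Let $x$ and $y$ be the ends of that first return. By \eqref{barrier}, $\chi(x)+\chi(y)>0$, so both are within $\eta R/4$ of $x_*$. There is therefore a $\theta/2$-small $h'$, supported in $B(x,R/2)\subset B$, with $h'(y)=x$. Then $x$ is periodic for $\tilde g=h'\circ g'$, and its orbit $O$ has average $\beta_*$. Compose $h'$ with a map close to the identity, supported in the same ball, that fixes $x$ and whose derivative there is a suitable homothety. In this way we may assume that $O$ is hyperbolic and $h'$ is small. The earlier perturbations are the identity on $G'\supset B$, so $\tilde g\in\U$.

The maps $\tilde g$ and $g'$ have the same first returns to $B$. Hence $S_\ell(\psi-\beta_*)\le0$ along all of them, and $\int\psi\,d\nu\le\beta_*$ for every ergodic measure $\nu$ of $\tilde g$ with $\nu(B)>0$. If $\nu(B)=0$, then $\nu$ is $g'$ invariant and $\int\psi\,d\nu\le\beta(g')\le\beta+\lambda<\beta_*$. This proves $(*)$.

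\subsection{Case II}

Here we take $\tilde g=g$. By Proposition \ref{tower} b), $\mu(M\setminus U)\le3W^8\xi$. In particular $P$ is not empty. Let $O$ be an orbit in $P$ on which the average $\beta_*$ of $\phi_1$ is largest. Since $g=f$ near $P$, it is a hyperbolic periodic orbit of $g$.

By Lemma \ref{block} a), an orbit segment of $g$ inside $U$ follows one orbit of $P$, and $|\phi_1-\phi_1(z)|\le5e^{-W}$ on $U_z$. So the sum of $\phi_1-\beta_*-5e^{-W}$ along such a segment is at most $2W$. The ergodic theorem gives
$$\beta(g)\le\beta_*+5e^{-W}+(2W+2)\,\mu(M\setminus U).$$
Since $u\le\beta(g)+\xi^4$, for large $W$ we get
\begin{equation}\label{near}
u+\xi\le\beta_*+\xi^{1/2}.
\end{equation}

Choose a moderate $s\le\rho'\delta^2$ with $(s/\delta)\Lip\phi_1\le\xi$. Fix $z\in O$ and put
$$B=B(z,s/2),\qquad\chi=\min\{1,\,2\Theta\,d(\cdot,O)/s\},\qquad\psi=\phi_1-2W\xi^{1/2}\chi.$$
Again $\psi-\phi_1$ is negligible. A point with $\chi<1$ enters $B$ in fewer than $W$ iterates. Consider a first return $x_0,\dots,x_{\ell-1}$ to $B$.

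If it is contained in $U$, then $x_k\in U_{f^k(z)}$ and $\ell$ is a multiple of the period of $z$. Moreover
$$\phi_1(x_k)-\phi_1(f^k(z))\le\min\{5e^{-W},\,d(x_k,O)\Lip\phi_1\}\le2W\xi^{1/2}\chi(x_k).$$
So $S_\ell(\psi-\beta_*)(x_0)\le0$.

If it is not contained in $U$, regard it as a cycle and apply Proposition \ref{tower} c) with $t=t_*+m_0$. The new jumps are at most $s/\delta\le\rho'D$, and the average of $\phi_1$ changes by at most $\xi$. By \eqref{calm} and \eqref{near}, $S_\ell(\phi_1-\beta_*)(x_0)\le\ell\xi^{1/2}$. On the other hand $\chi(x_k)=1$ for $1\le k\le\ell-W$, and also whenever $x_k\notin U$. Thus $S_\ell\chi(x_0)\ge\max\{1,\ell-W\}\ge\ell/(2W)$, and once more $S_\ell(\psi-\beta_*)(x_0)\le0$.

It follows that $\int\psi\,d\nu\le\beta_*$ for every ergodic $\nu$ with $\nu(B)>0$. If $\nu(B)=0$, then $\chi=1$ almost everywhere and $\int\psi\,d\nu\le u-2W\xi^{1/2}<\beta_*$. This proves $(*)$.

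\subsection{The last perturbation}

It remains to make the maximizing orbit persist. We split orbits into stays near $O$ and excursions, as is done for hyperbolic systems in \cite{YH,Co}. Here property $(*)$ takes the place of global hyperbolicity.

\begin{proposition}\label{lock}
If $(\tilde g,\psi)$ satisfies $(*)$ and $\psi$ is Lipschitz, then $(\tilde g,\psi_t)$ is locked for every $t>0$, where $\psi_t=\psi-t\,d(\cdot,O)$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\tilde g$, $\psi$ and $t$. Let $z\in O$ and $B$ be as in $(*)$, and let $q$ be the period. For $g$ that is $C^1$ close to $\tilde g$, let $z_g$ be the continuation of $z$, and let $\beta_g$ be the average of $\psi_t$ on its orbit. Then $\beta_g\to\beta_*$ as $g\to\tilde g$.

Choose $B_0=B(z,r_0)\subset B$ so small that the following hold for all $g$ near $\tilde g$. No point of $B_0$ returns to it in fewer than $q$ steps. The point of $O$ nearest to any point of $g^q(B_0)$ is $z$. If $x,g^q(x),\dots,g^{jq}(x)\in B_0$, then
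\begin{equation}\label{hyp}
d(g^k(x),g^k(z_g))\le C\big(d(x,z_g)+d(g^{jq}(x),z_g)\big)\vartheta^{\min\{k,jq-k\}},\qquad0\le k\le jq,
\end{equation}
with a fixed $\vartheta<1$. This is the usual estimate near a hyperbolic periodic orbit.

Let $B_1=B(z,r_1)$, with $r_1<r_0$. A first return of $g$ to $B_1$, of length $\ell$, is {\it local} if $g^{iq}(x)\in B_0$ whenever $0\le iq\le\ell$. In that case $q$ divides $\ell$. Otherwise it is an {\it excursion}, and it contains a point at distance at least $r_0$ from $O$. A {\it stay} is a concatenation of consecutive local returns. By \eqref{hyp} we can fix $r_1$ so that, for $g$ near $\tilde g$, the sum of $\psi_t-\beta_g$ along every stay is at most $tr_0/4$.

We claim that there is $c_2>0$ such that, for $g$ near $\tilde g$, every excursion satisfies
\begin{equation}\label{exc}
S_\ell(\psi_t-\beta_g)\le-tr_0/4-c_2\ell.
\end{equation}
Every $\tilde g$ invariant measure on the compact set $M\setminus B_1$ has $\int\psi_t\,d\nu<\beta_*$. By compactness there are $\ell_0$ and $c_3>0$ such that $\psi_t-\beta_*$ has average at most $-2c_3$ on each orbit segment of $\tilde g$ of length $\ell_0$ that avoids $B_1$. For $g$ near $\tilde g$, the corresponding averages of $\psi_t-\beta_g$ are then at most $-c_3$. This proves \eqref{exc} for excursions longer than some $\ell_1$.

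As $g\to\tilde g$, excursions of length at most $\ell_1$ accumulate only on orbit segments of $\tilde g$ from $B$ to $B$ that contain a point at distance at least $r_0$ from $O$. By $(*)$, the sum of $\psi_t-\beta_*$ along such a segment is at most $-tr_0$. So \eqref{exc} holds for these excursions too, if $c_2\le tr_0/(4\ell_1)$. Let $\mathcal V$ be a neighborhood of $\tilde g$ in which all the above holds.

Let $\omega$ be a Dini modulus, $g\in\mathcal V$ and $\|\zeta\|_\omega<\infty$. Let $\zeta_g$ be the average of $\zeta$ on the orbit of $z_g$. By \eqref{hyp}, the sum of $\zeta-\zeta_g$ along a stay is at most $C_\omega\|\zeta\|_\omega$, where $C_\omega=2\sum_{k\ge0}\omega(2C\vartheta^k)<\infty$. Suppose that $(C_\omega+2)\|\zeta\|_\omega<\min\{c_2,c_3\}/2$, and put $\Psi=\psi_t+\zeta-\beta_g-\zeta_g$. Let $\nu$ be an ergodic measure of $g$ other than the one on the orbit of $z_g$. We must show that $\int\Psi\,d\nu<0$.

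If $\nu(B_1)=0$, then $\int\Psi\,d\nu\le-c_3+2\|\zeta\|_\infty<0$. Otherwise a typical orbit alternates between stays, possibly empty, and excursions. The excursions take up a positive fraction of the time, since by \eqref{hyp} the only point of $B_1$ whose past and future returns are all local is $z_g$. The sum of $\Psi$ along a stay and the following excursion, of length $\ell$, is at most $-c_2\ell/2$. The ergodic theorem gives $\int\Psi\,d\nu<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
For each large $W$ we have found $\tilde g\in\U$ and $\psi$ satisfying $(*)$, with $\|\psi-\phi\|_\infty\le e^{-cW}$ and $\Lip(\psi-\phi)\le e^{CW}$. The constants $c$ and $C$ depend on neither $W$ nor $\phi$. For $\alpha_0=c/(2c+2C)$,
$$\|\psi-\phi\|_{\alpha_0}\le e^{-cW}+(2e^{-cW})^{1-\alpha_0}e^{\alpha_0CW}\le3e^{-cW/2}.$$
Take $W$ large, and then apply Proposition \ref{lock} with $t$ small.
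\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{banach}]
Let $\mathcal A$ be the interior of the set of pairs that satisfy the conclusion. Suppose that $(g,\psi)$ is locked and $\psi$ is Lipschitz. Consider the functions $\zeta\in\Hol(M)$ such that, for every $g'\in\mathcal V$, the continuation of $O$ carries the only maximizing measure of $(g',\psi+\zeta)$. They form a convex set that contains a ball about $0$ in each $C^\alpha(M)$, hence a neighborhood of $0$ in $\Hol(M)$. So $(g,\psi)\in\mathcal A$.

Now let $\U$ be open and nonempty, and let $\mathcal N$ be a neighborhood in $\Hol(M)$ of some $\phi\in C^\gamma(M)$. Take $\alpha<\min\{\gamma,\alpha_0\}$. Then $\mathcal N$ contains an open $C^\alpha$ ball about $\phi$, and this ball contains a Lipschitz function. By Theorem \ref{precise}, $\U\times\mathcal N$ contains a locked pair with a Lipschitz potential. Thus $\mathcal A$ is dense.

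For the corollary, locked pairs are interior points by definition. They are dense because the Lipschitz functions are dense in $c^\omega(M)$ and $\|\cdot\|_\omega$ is bounded by a multiple of $\|\cdot\|_{\alpha_0}$. The last assertion follows from the Kuratowski--Ulam theorem, since both factors are second countable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer, {\it The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BGT} T. C. Batista, J. S. Gonschorowski and F. A. Tal, Density of the set of endomorphisms with a maximizing measure supported on a periodic orbit, arXiv:1406.7027.

\bibitem{Be} A. Bernshteyn, Distributed algorithms, the Lov\'asz local lemma, and descriptive combinatorics, arXiv:2004.04905.

\bibitem{Bh} R. Bhatia, {\it Matrix analysis}, Springer, 1997.

\bibitem{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, {\it Invent. Math.} 158 (2004), 33--104.

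\bibitem{Co} G. Contreras, Ground states are generically a periodic orbit, {\it Invent. Math.} 205 (2016), 383--412.

\bibitem{HHJL1} Z. Hao, Y. Huang, O. Jenkinson and Z. Li, Joint typical periodic optimization, arXiv:2502.12269.

\bibitem{HHJL2} Z. Hao, Y. Huang, O. Jenkinson and Z. Li, Joint typical periodic optimization: systems with stable hyperbolicity, arXiv:2605.01550.

\bibitem{Ha} S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, {\it Ann. of Math.} 145 (1997), 81--137.

\bibitem{HJXZ} W. Huang, O. Jenkinson, L. Xu and Y. Zhang, Typical periodic optimization for dynamical systems: symbolic dynamics, {\it Invent. Math.} (2026), arXiv:2603.07224.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, Ergodic optimization theory for a class of typical maps, arXiv:1904.01915.

\bibitem{HO} B. R. Hunt and E. Ott, Optimal periodic orbits of chaotic systems occur at low period, {\it Phys. Rev. E} 54 (1996), 328--337.

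\bibitem{Je} O. Jenkinson, Ergodic optimization in dynamical systems, {\it Ergodic Theory Dynam. Systems} 39 (2019), 2593--2618.

\bibitem{JLS} Y. Jiang, Z. Li and Y. Sun, Typical periodic optimization and freezing phase transition: Dini potentials and beyond, arXiv:2610.31327.

\bibitem{KH} V. Yu. Kaloshin and B. R. Hunt, A stretched exponential bound on the rate of growth of the number of periodic points for prevalent diffeomorphisms, arXiv:math/0012224.

\bibitem{Li} N. Linial, Locality in distributed graph algorithms, {\it SIAM J. Comput.} 21 (1992), 193--201.

\bibitem{Pu} C. Pugh, The closing lemma, {\it Amer. J. Math.} 89 (1967), 956--1009.

\bibitem{PR} C. Pugh and C. Robinson, The $C^1$ closing lemma, including Hamiltonians, {\it Ergodic Theory Dynam. Systems} 3 (1983), 261--313.

\bibitem{TA} F. A. Tal and S. Addas-Zanata, On maximizing measures of homeomorphisms on compact manifolds, {\it Fund. Math.} 200 (2008), 145--159.

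\bibitem{YZ} D. Yang and J. Zhang, Ergodic optimization for some dynamical systems beyond uniform hyperbolicity, arXiv:2005.09315.

\bibitem{YHO} T.-H. Yang, B. R. Hunt and E. Ott, Optimal periodic orbits of continuous time chaotic systems, {\it Phys. Rev. E} 62 (2000), 1950--1959.

\bibitem{YH} G. Yuan and B. R. Hunt, Optimal orbits of hyperbolic systems, {\it Nonlinearity} 12 (1999), 1207--1224.

\end{thebibliography}

\end{document}
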